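\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[shortlabels]{enumitem}
\numberwithin{equation}{section}
\setlist[enumerate,1]{label={\rm(\roman*)}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathbb A}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cW}{\mathcal W}
\newcommand{\perf}{\mathrm{perf}}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\divi}{div}

\title[Unirationality and the Hasse principle]{Unirationality and the Hasse principle\\ in positive characteristic}
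\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a necessary and sufficient criterion for unirationality for a class of Artin--Schreier covers of affine space, in every dimension and every positive characteristic. The criterion is arithmetic: it asks for a rational point on a projective scheme over $\F_p(T)$. For surfaces in this class we deduce a local--global principle and an algorithm. For smooth projective threefolds we show that deciding unirationality is at least as hard as deciding whether a curve of genus one over a global function field has a rational point.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Over the complex numbers, Castelnuovo's criterion tells us which surfaces are unirational. In characteristic $p>0$ there are many more unirational surfaces, and no criterion is known. The quasi-elliptic Enriques surfaces of Katsura and Sch\"utt \cite{KS} are unirational. So are the supersingular K3 surfaces in characteristic $2$ \cite{RS} and, by recent work of Zou \cite{Zou}, those of Artin invariant at most $9$ in any characteristic.

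A unirational surface is supersingular, that is, $\rho=b_2$ \cite{Sh74}. Shioda and Katsura proved the converse for Fermat surfaces \cite{SK}. Shioda conjectured it for all simply connected surfaces \cite{Sh77}, but Church found a counterexample \cite{Church}. This leaves the question of what unirationality does depend on.

We answer this question for an infinite class of varieties in each dimension. The normal forms of \cite[Theorem 1.1]{KS} are, apart from a constant term, additive in the two fibre coordinates. We pass to the next case, that of equations built from products of two additive polynomials. Here unirationality turns out to be a Diophantine property.

Let $k$ be an algebraically closed field of characteristic $p$, and let $q=p^a$. Write $\tau$ for the operator $x\mapsto x^p$. Let $\Lambda=\F_q\{\tau,\tau^{-1}\}$ be the ring of twisted Laurent polynomials and $D$ its skew field of fractions. The field $D$ has an involution $*$ which fixes $\F_q$ and inverts $\tau$. The central elements fixed by $*$ form the global field
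\[
K=\F_p(T),\qquad T=\tau^a+\tau^{-a}.
\]
For a matrix $A$ over $D$, we denote its conjugate transpose by $A^*$. A \emph{hermitian system} in $n\ge2$ variables is a tuple $H=(H_1,\dots,H_m)$ of $K$-linearly independent matrices $H_i=H_i^*\in M_n(\Lambda)$. A \emph{zero} of $H$ is a non-zero column $v\in D^n$ with $v^*H_iv=0$ for all $i$. For large $N$, the equations
\begin{equation}\label{eq:V}
V_N(H):\quad z_{ij}^p-z_{ij}=\sum_{s=1}^n x_s\,\bigl((H_ix)_s\bigr)^{q^{N+j}}
\qquad(1\le i\le m,\ 1\le j\le n)
\end{equation}
are polynomial and define a smooth irreducible variety of dimension $n$ over $k$.

\begin{theorem}\label{thm:main}
Let $H$ be a hermitian system and let $N$ be sufficiently large. The following are equivalent:
\begin{enumerate}
\item $V_N(H)$ contains a rational curve;
\item $V_N(H)$ is uniruled;
\item $H$ has a zero.
\end{enumerate}
If $H$ is regular, then they are also equivalent to each of the following:
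\begin{enumerate}[resume]
\item $V_N(H)$ is unirational;
\item there is a purely inseparable dominant rational map $\PP^n\dashrightarrow V_N(H)$.
\end{enumerate}
\end{theorem}

The condition on $N$ is explicit; see Section~\ref{s:eq}. Regularity is a non-degeneracy condition defined there. It can be achieved without changing the zeros whenever some linear combination of the $H_i$ is invertible.

Up to scalars, the zeros of $H$ are the $K$-rational points of a projective $K$-scheme $\cW(H)$. Each place of $K$ thus gives an obstruction to the unirationality of a variety over the algebraically closed field $k$. Our first application says that for surfaces there are no further obstructions.

\begin{theorem}\label{thm:surf}
Let $n=2$ and let $N$ be sufficiently large. The surface $V_N(H)$ is uniruled if and only if some connected component of $\cW(H)$ has a point over every completion of $K$. There is an algorithm which decides whether this holds. For regular $H$, the same condition characterizes unirationality.
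\end{theorem}

The simplest instance already shows that the criterion is finer than the classical invariants.

\begin{corollary}\label{cor:ex}
For $c\in\F_p$, let $S_c$ be a smooth projective model of the surface
\begin{equation}\label{eq:Sc}
z_j^p-z_j=x^{1+p^j}-y^{1+p^{j+1}}-c\,y^{1+p^j}-y^{1+p^{j-1}}\qquad(j=7,8).
\end{equation}
Every $S_c$ is simply connected and supersingular. It is unirational if $c=t^2+t^{-2}$ for some $t\in\F_p^\times$, and it is not uniruled otherwise.
\end{corollary}

Our second application shows that the situation changes in dimension three.

\begin{theorem}\label{thm:three}
Let $C$ be a smooth projective curve of genus one over a global function field $K'$ of characteristic $p$. One can effectively construct a smooth projective threefold $X_C$ over $\overline\F_p$, birational to some $V_N(H)$, such that
\begin{enumerate}
\item $X_C$ is unirational if $C(K')\neq\emptyset$;
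\item $X_C$ is not uniruled if $C(K')=\emptyset$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:three}
Fix a prime $p$.
\begin{enumerate}
\item The local--global principle of Theorem~\ref{thm:surf} fails for $n=3$. Every non-zero element of the Tate--Shafarevich group of an elliptic curve over a global function field of characteristic $p$ gives a counterexample.
\item An algorithm deciding the unirationality, or the uniruledness, of smooth projective threefolds over $\overline\F_p$ would decide the existence of rational points on all genus one curves over global function fields of characteristic $p$.
\end{enumerate}
\end{corollary}

For comparison, the usual descent procedure for the last problem relies on the finiteness of the Tate--Shafarevich group to guarantee termination.

We do not obtain a criterion for arbitrary surfaces. In particular, our method does not settle Artin's unirationality conjecture for K3 surfaces of Artin invariant $10$, the case left open in \cite{Zou}.

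The main work lies in the implication (i)$\Rightarrow$(iii) of Theorem~\ref{thm:main}. The coordinates of a rational curve span a lattice over $\F_q\{\tau\}$, normed by degree. We show that the coefficients of the longest vector of a reduced basis form a zero of $H$. The reduction theory follows Mahler \cite{Mahler}, and the idea of treating a function field as a normed module over additive polynomials is familiar from Drinfeld modules; see \cite{Poonen}. The required height bound is close in spirit to Oesterl\'e's finiteness theorem for wound unipotent groups \cite{Oesterle} and to the comparison of poles in \cite[Lemma 12.1]{KS}. By different methods, Boege and Yashfe \cite{BY} have encoded Diophantine problems over $\F_p(T)$ in the recognition of algebraic matroids.

\subsection*{Organization of the paper}
Sections~\ref{s:basics} and~\ref{s:eq} set up the algebra and the varieties \eqref{eq:V}. In Section~\ref{s:nf}, a zero of $H$ is used to bring the equations into a normal form which exhibits a ruling. Sections~\ref{s:height} and~\ref{s:red} provide the height bound and the reduced bases, and Section~\ref{s:pf} combines them to prove Theorem~\ref{thm:main}. The last two sections treat surfaces and threefolds.

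\section{Basics on twisted polynomials}\label{s:basics}

A general reference for additive polynomials is \cite[Chapter 1]{Goss}. Let $R=\F_q\{\tau\}\subset\Lambda$, with the rule $\tau c=c^p\tau$. The element $\pi=\tau^a$ is central. The centre of $D$ is $Z=\F_p(\pi)$, and
\[
D=\Lambda\otimes_{\F_p[\pi^{\pm1}]}Z.
\]
This is the cyclic algebra of degree $a$ attached to the constant extension $\F_q(\pi)/Z$ and the element $\pi$. It is therefore split at all places of $Z$ other than $\pi=0,\infty$. The involution is given by $(c\tau^l)^*=\tau^{-l}c$. On $Z$ it induces the non-trivial automorphism of the separable quadratic extension $Z/K$.

For $b\in\Lambda$ with highest term $c\tau^l$, put $|b|=p^l$. This extends to a non-archimedean absolute value on $D$. Every $b\in D^\times$ has a \emph{leading monomial} $c\tau^l$, characterized by $|b-c\tau^l|<|b|$. Subtracting leading monomials repeatedly, we see that
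\begin{equation}\label{eq:round}
D=R+\{b\in D:|b|<1\}.
\end{equation}

Let $F\supset k$ be a field. The ring $\Lambda$ acts on its perfect closure $F^\perf$. For $f,f'\in F^\perf$ we write $f\equiv f'$ if $f-f'=z^p-z$ for some $z\in F^\perf$. If $f-f'\in F$, then $z\in F$, since $z$ is separable over $F$. For columns $x,y$ we put $\langle x,y\rangle=\sum x_sy_s$. Since $c\,x^{p^l}y\equiv x\,(cy)^{p^{-l}}$ for $c\in\F_q$ and $x,y\in F^\perf$, every matrix $A$ over $\Lambda$ satisfies
\begin{equation}\label{eq:adj}
\langle Ax,y\rangle\equiv\langle x,A^*y\rangle.
\end{equation}

For a hermitian system $H$, consider the Grassmannian of $K$-subspaces of $D^n$ of dimension $\dim_KD$. We define $\cW(H)$ as the closed subscheme of those subspaces $U$ which are stable under right multiplication by $D$ and satisfy $u^*H_iu'=0$ for all $u,u'\in U$ and all $i$. Its $K$-points are the subspaces $vD$, where $v$ is a zero of $H$.

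\section{The defining equations}\label{s:eq}

The right-hand side of \eqref{eq:V} is $\langle x,\pi^{N+j}H_ix\rangle$. Let $\cC(H)$ be the finite set of matrices
\[
C=\sum_{i=1}^mc_iH_i,\qquad c_i\in\F_p[\pi]\text{ of degree less than $n$ in $\pi$, not all zero}.
\]
The non-trivial $\F_p$-linear combinations of the right-hand sides of \eqref{eq:V} are the expressions $\langle x,\pi^{N+1}Cx\rangle$ with $C\in\cC(H)$. By Galois descent, the hermitian matrices form a $K$-structure on the $Z$-vector space $M_n(D)$. Hence the $H_i$ are linearly independent over $Z$, and $0\notin\cC(H)$.

We call $H$ \emph{regular} if every $C\in\cC(H)$ is invertible over $D$.

\begin{lemma}\label{lem:regular}
If the $Z$-span of the $H_i$ contains an invertible matrix, then their $K$-span has a basis which is a regular hermitian system.
\end{lemma}

\begin{proof}
For each non-zero tuple $(c_i)\in Z^m$, the polynomial $\Nrd(\sum_{i,l}c_ig_{il}H_l)$ in the variables $g_{il}$ is non-zero. Since $\F_p[T]$ is infinite, there is a matrix $(g_{il})\in M_m(\F_p[T])$ with non-zero determinant at which the finitely many relevant polynomials do not vanish. The matrices $\sum_lg_{il}H_l$ form the required basis.
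\end{proof}

We call $N$ \emph{admissible} for $H$ if the following conditions hold:
\begin{enumerate}[label={\rm(A\arabic*)}]
\item $\pi^NH_i\in M_n(R)$ for all $i$, and $q^N\ge8pn^2$;
\item if $H$ is regular, then $\pi^{2N+2}C+C^*$ is invertible for every $C\in\cC(H)$.
\end{enumerate}
This is the meaning of ``sufficiently large'' in the introduction.

\begin{lemma}\label{lem:irred}
All but finitely many $N\ge1$ are admissible. For admissible $N$, the scheme $V_N(H)$ is an irreducible finite \'etale cover of $\A^n$.
\end{lemma}

\begin{proof}
For invertible $C$, the polynomial $\Nrd(XC+C^*)\in Z[X]$ is non-zero. This gives the first claim.

By (A1), for $C\in\cC(H)$ the polynomial $\langle x,\pi^{N+1}Cx\rangle$ is a non-zero linear combination of monomials $x_sx_t^{p^l}$ with $l\ge1$. None of these is a $p$th power. If the polynomial were equal to $z^p-z$ with $z\in k(x)$, then $z$ would be a non-constant polynomial, and the homogeneous part of top degree would be a $p$th power. Irreducibility now follows from Artin--Schreier theory.
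\end{proof}

\section{Normal form along a zero}\label{s:nf}

\begin{lemma}\label{lem:linear}
Let $F$ be a perfect field of characteristic $p$. Let $\ell_i,b_i\in F$ for $1\le i\le d$, with the $\ell_i$ linearly independent over $\F_p$. The extension of $F(y)$ defined by the equations $z_i^p-z_i=\ell_iy+b_i$ is a rational function field over $F$.
\end{lemma}

\begin{proof}
Suppose inductively that $F(y,z_1,\dots,z_{i-1})=F(s)$, where $y$ is an additive polynomial in $s$ plus a constant. Since $F$ is perfect, translating $z_i$ by an element of $F[s]$ turns the next equation into $s'^p-s'=\ell s+b$ with $\ell,b\in F$. The independence of the $\ell_i$ shows that this extension remains non-trivial over $\overline F$. Hence $\ell\neq0$, and $s=(s'^p-s'-b)/\ell$ completes the induction.
\end{proof}

\begin{proposition}\label{prop:ruling}
Let $N$ be admissible and suppose that $H$ has a zero. Then $V=V_N(H)$ is uniruled. If $H$ is regular, there is a purely inseparable dominant rational map $\PP^n\dashrightarrow V$.
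\end{proposition}

\begin{proof}
Clear the denominators of a zero and apply the Euclidean algorithm to its entries. This shows that a right multiple of it is the first column of a matrix $A\in GL_n(\Lambda)$. The substitution $x=Ay$ identifies $k(x_1,\dots,x_n)^\perf$ with $k(y_1,\dots,y_n)^\perf$. Put $F=k(y_2,\dots,y_n)^\perf$.

Let $B$ lie in the $\F_p$-span of the matrices $\pi^{N+j}H_i$, and put $B'=A^*BA$. Then $B'_{11}=0$, so \eqref{eq:adj} gives the normal form
\begin{equation}\label{eq:nf}
\langle x,Bx\rangle\equiv\ell_B\,y_1+b_B,\qquad
\ell_B=\sum_{s\ge2}(B'+B'^*)_{1s}(y_s)\in F,\quad b_B\in F.
\end{equation}
Choose a basis of the kernel of the $\F_p$-linear map $B\mapsto\ell_B$ and extend it to a basis of the whole span. The Artin--Schreier equations belonging to the kernel define a finite extension $F'/F$. Lemma~\ref{lem:linear}, applied over $F'$ to the remaining equations, yields
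\[
k(V)^\perf=F'(s)^\perf .
\]
As $k(V)$ is finitely generated, it lies in a field $F''(s^{1/p^e})$ with $F''\subset F'$ finitely generated of transcendence degree $n-1$. Thus $V$ is uniruled.

If $\ell_B=0$, then the first row of $A^*(B+B^*)A$ vanishes. For regular $H$, this forces $B=0$ by (A2). Then $F'=F$, so that $k(V)^\perf=k(y_2,\dots,y_n,s)^\perf$. This proves the second claim.
\end{proof}

\section{A height bound}\label{s:height}

In this section and the next, $F$ is the function field of a smooth projective curve of genus $g$ over $k$. For a divisor $P$ with rational coefficients, $L(P)$ denotes the space of $f\in F$ with $\divi(f)\ge-P$, together with $0$.

\begin{proposition}\label{prop:height}
Let $\Delta$ be an effective divisor. Let $e_1,\dots,e_r\in L(\Delta)$ be functions whose differentials are linearly independent over $\F_q$, and let $y_1,\dots,y_r\in F$ be regular outside $\Delta$. Suppose that
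\begin{equation}\label{eq:wound}
z_j^p-z_j=\sum_{s=1}^re_s\,y_s^{q^j}+w_j\qquad(1\le j\le r)
\end{equation}
for some $z_j\in F$ and $w_j\in L(2q^j\Delta)$. Then the least effective divisor $Y$ with $y_1,\dots,y_r\in L(Y)$ satisfies
\[
\deg Y\le8\deg\Delta+4g-4.
\]
\end{proposition}

\begin{proof}
The right-hand side of \eqref{eq:wound} lies in $L(q^j(Y+2\Delta))$. At a pole of $z_j$, the pole order of $z_j^p-z_j$ is $p$ times that of $z_j$. Hence
\[
z_j+w_j\in L(q^jY_1),\qquad\text{where } Y_1=\tfrac1pY+2\Delta.
\]
Write $f'=df/de_1$, and put $E=\divi(de_1)+2\Delta$. This is an effective divisor of degree $2g-2+2\deg\Delta$. If $P$ is effective and supported on $\Delta$, then $f\in L(P)$ implies $\divi(df)\ge-P-\Delta$, and so $f'\in L(P-\Delta+E)$. In particular, $e_s'\in L(E)$. Differentiating \eqref{eq:wound} gives
\[
\sum_se_s'\,y_s^{q^j}=-(z_j+w_j)'\in L(q^jY_1+E).
\]
We raise this to the power $q^{r-j}$ and obtain
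\begin{equation}\label{eq:moore}
\sum_s(e_s')^{q^{r-j}}\,y_s^{q^r}\in L(q^rY_1+q^{r-j}E)\qquad(1\le j\le r).
\end{equation}

The determinant $\delta=\det\bigl((e_s')^{q^{r-j}}\bigr)$ is a Moore determinant. It is non-zero because the $e_s'$ are linearly independent over $\F_q$; see \cite[Section 1.3]{Goss}. Moreover $\delta\in L(\nu E)$, where $\nu=1+q+\dots+q^{r-1}<q^r$. Cramer's rule applied to \eqref{eq:moore} shows that $\delta y_s^{q^r}\in L(q^rY_1+\nu E)$ for all $s$. Since $\nu E+\divi(\delta)$ is effective, we conclude that
\[
q^rY\le q^rY_1+\nu E+\divi(\delta).
\]
Taking degrees gives $(1-1/p)\deg Y\le2\deg\Delta+\deg E=4\deg\Delta+2g-2$. The claim follows since $p\ge2$.
\end{proof}

\begin{remark}
For $p=2$, $q=4$ and $r=1$, equation \eqref{eq:wound} reads $z^2+z=ey^4+w$. This is a quasi-elliptic curve in the shape of Queen's equations from \cite[Sections 4--6]{KS}. Proposition~\ref{prop:height} bounds the integral points on this curve and on its higher-dimensional analogues.
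\end{remark}

\section{Reduced bases}\label{s:red}

A function $f\in F^\perf$ has a pole divisor $(f)_\infty$ with coefficients in $\mathbb Z[1/p]$. Let $h(f)$ be its degree, which vanishes exactly when $f\in k$. For $b\in\Lambda$ we have
\begin{equation}\label{eq:poles}
(b(f))_\infty=|b|\cdot(f)_\infty,
\end{equation}
because the highest term of $b$ dominates at every pole of $f$. Thus $F^\perf/k$ is a torsion-free $\Lambda$-module. It embeds in the left $D$-vector space $D\otimes_\Lambda(F^\perf/k)$, to which $h$ extends with
\[
h(bf)=|b|\,h(f),\qquad h(f_1+f_2)\le h(f_1)+h(f_2),\qquad h(f)>0\ \text{ for } f\ne0.
\]
Let $W$ be a subspace of dimension $r\ge1$ spanned by elements of $F/k$, and let $M=W\cap(F/k)$. This is an $R$-module, and $h\ge1$ on $M\setminus\{0\}$.

\begin{lemma}\label{lem:reduced}
There are a norm $\|\cdot\|\colon W\to p^{\mathbb Z}\cup\{0\}$ and an $R$-basis $e_1,\dots,e_r$ of $M$ with the following properties:
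\begin{enumerate}
\item $h(f)/r\le\|f\|<p\,h(f)$ for all non-zero $f\in W$;
\item $1/r\le\|e_1\|\le\dots\le\|e_r\|$;
\item $\|\sum b_se_s\|=\max_s|b_s|\,\|e_s\|$ for all $b_s\in D$;
\item $de_1,\dots,de_r$ are linearly independent over $\F_q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Define $\|f\|$ as the infimum of $\max_l|b_l|$ over all finite expressions $f=\sum b_lf_l$ with $b_l\in D$, $f_l\in W$ and $h(f_l)\le1$. This function is ultrametric and satisfies $\|bf\|=|b|\,\|f\|$. An expression with a single term gives the upper bound in (i).

If an expression has more than $r$ terms, take a linear relation among the $f_l$ and divide it on the left by a coefficient of largest absolute value. This eliminates one term without increasing $\max_l|b_l|$. So $r$ terms suffice, which gives the lower bound in (i). In particular, the infimum is attained for $f\ne0$.

On $M\setminus\{0\}$ the norm takes values in $p^{\mathbb Z}$ and is at least $1/r$. We can therefore choose successively $e_s\in M$ of least norm outside the $D$-span of $e_1,\dots,e_{s-1}$. Then (ii) holds.

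Suppose that (iii) fails for some $(b_s)$. Let $S$ be the set of indices at which the maximum is attained, and let $t=\max S$. After scaling, we may assume $b_t=1$. For $s\in S$ we have $|b_s|=\|e_t\|/\|e_s\|\ge1$, so the leading monomial $\tilde b_s$ of $b_s$ lies in $R$. The element $\sum_{s\in S}\tilde b_se_s$ of $M$ has norm less than $\|e_t\|$ and lies outside the span of $e_1,\dots,e_{t-1}$. This contradicts the choice of $e_t$.

To see that the $e_s$ generate $M$, take $f=\sum b_se_s\in M$. By \eqref{eq:round}, we may assume that all $|b_s|<1$. If $f\ne0$ and $t$ is the largest index with $b_t\ne0$, then $\|f\|<\|e_t\|$ gives the same contradiction.

Finally, suppose that $f=\sum c_se_s$ with $c_s\in\F_q$ satisfies $df=0$. Then $f$ is the class of a $p$th power in $F$, so $\tau^{-1}f\in M$. Since the $e_s$ form an $R$-basis of $M$, all $c_s$ vanish.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{s:pf}

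We prove the key implication for curves of any given genus.

\begin{proposition}\label{prop:curve}
Let $N$ be admissible with $q^N\ge4pn(2n+g)$. If $V_N(H)$ contains a curve of geometric genus $g$, then $H$ has a zero.
\end{proposition}

\begin{proof}
Let $F$ be the function field of the curve. Its coordinates give a non-constant $x\in F^n$ with
\begin{equation}\label{eq:oncurve}
\langle x,\pi^{N+j}H_ix\rangle\equiv0\qquad(1\le i\le m,\ 1\le j\le n).
\end{equation}
Apply Lemma~\ref{lem:reduced} to the span $W$ of $x_1,\dots,x_n$, which has dimension $r$ with $1\le r\le n$. Lifting the $e_s$ to $F$, we can write
\[
x=Ae+c,\qquad A\in M_{n\times r}(R),\quad c\in k^n.
\]
The last column $v$ of $A$ is non-zero, since the $x_s$ span $W$. We claim that $v$ is a zero of $H$.

Fix $i$ and put $G=A^*H_iA$. Assume that $G_{rr}=v^*H_iv$ is non-zero. Since $G_{rr}^*=G_{rr}$, its highest term has non-negative degree. Therefore
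\begin{equation}\label{eq:mu}
\mu:=\max_{s,t}|G_{st}|\,\|e_t\|\ \ge\ \|e_r\|.
\end{equation}
The divisor
\[
\Delta=\sum_{t=1}^r\frac{\mu}{\|e_t\|}\,(e_t)_\infty
\]
is integral by \eqref{eq:mu}, and all $e_t$ lie in $L(\Delta)$. Lemma~\ref{lem:reduced}(i) gives $\deg\Delta\le r^2\mu$. By \eqref{eq:poles}, for $b\in R$ and $\lambda>0$,
\begin{equation}\label{eq:small}
|b|\,\|e_t\|\le\lambda\mu\quad\Longrightarrow\quad b(e_t)\in L(\lambda\Delta).
\end{equation}

For a matrix $B$ over $\Lambda$, let $B^+$ and $B^0$ denote its parts of positive degree and of degree zero in $\tau$. Applying \eqref{eq:adj} to the part of negative degree, we find
\begin{equation}\label{eq:plus}
\langle e,Be\rangle\equiv\langle e,(B+B^*)^+e\rangle+\langle e,B^0e\rangle.
\end{equation}
Put $y=(\pi^NG)^+e\in F^r$. Its entries are regular outside $\Delta$. An entry $G_{st}$ attaining the maximum in \eqref{eq:mu} has $|G_{st}|\ge1$, so its highest term contributes to $y$. By Lemma~\ref{lem:reduced}(iii),
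\begin{equation}\label{eq:large}
\max_s\|y_s\|=q^N\mu.
\end{equation}

Now take $B=\pi^{N+j}G$ with $1\le j\le r$. Since $G$ is hermitian,
\[
(B+B^*)^+=\pi^j(\pi^NG)^++\bigl[(\pi^{N+j}G)^+-\pi^j(\pi^NG)^+\bigr]+(\pi^{-N-j}G)^+.
\]
The entries of the bracket have absolute value at most $q^j$. The entries of the last summand are no larger than those of $G$. By \eqref{eq:mu} and \eqref{eq:small}, both summands send $e$ to a column with entries in $L(q^j\Delta)$.

Substitute $x=Ae+c$ in \eqref{eq:oncurve}. By \eqref{eq:adj}, the terms involving $c$ are congruent to a $k$-linear combination of $1,e_1,\dots,e_r$. Together with \eqref{eq:plus}, this gives
\[
\sum_se_s\,y_s^{q^j}+w_j\equiv0,\qquad w_j\in L(2q^j\Delta)\qquad(1\le j\le r).
\]
Proposition~\ref{prop:height} applies by Lemma~\ref{lem:reduced}(iv). It shows that $h(y_s)\le8r^2\mu+4g$ for all $s$. Using \eqref{eq:large}, Lemma~\ref{lem:reduced}(i) and $\mu\ge1/r$, we obtain
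\[
q^N\mu<p\,(8r^2\mu+4g)\le4pr(2r+g)\,\mu.
\]
This contradicts the assumption on $N$. Hence $v^*H_iv=0$ for every $i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $N$ be admissible. Proposition~\ref{prop:curve} with $g=0$ gives (i)$\Rightarrow$(iii). Proposition~\ref{prop:ruling} gives (iii)$\Rightarrow$(ii) and, for regular $H$, (iii)$\Rightarrow$(v). The implications (v)$\Rightarrow$(iv)$\Rightarrow$(ii)$\Rightarrow$(i) hold for every variety of positive dimension.
\end{proof}

\section{Surfaces and the Hasse principle}\label{s:surf}

We use two standard facts about a global function field.
\begin{enumerate}[label={\rm(F\arabic*)}]
\item A central simple algebra has index equal to the least common multiple of its local indices; see \cite[Section 32]{Reiner}.
\item Non-degenerate hermitian forms over a division algebra with an involution of the second kind are classified by their rank and discriminant. This follows from Harder's theorem \cite{Harder} that $H^1$ vanishes for simply connected semisimple groups, applied to the special unitary group.
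\end{enumerate}
By (F2) and the Hasse norm theorem, such a form is hyperbolic if it is hyperbolic at every place of the fixed field which does not split in the centre.

\subsection{Proof of Theorem~\ref{thm:surf}}
By Theorem~\ref{thm:main}, the first assertion amounts to the following statement.

\begin{proposition}\label{prop:hasse}
Let $n=2$. If a connected component $\cW_0$ of $\cW(H)$ has a point over every completion of $K$, then $H$ has a zero.
\end{proposition}

\begin{proof}
Suppose that $H$ has no zero.

\emph{Step 1: an invertible form.}
The $K$-span of the $H_i$ contains an invertible matrix $H_0$. Indeed, suppose that all $H_i$ are singular. A common kernel vector would be a zero, so two of them have different kernels. In a basis of $D^2$ formed by the two kernel vectors, their sum is diagonal and invertible.

Let $M=D^2$, a right $D$-module. The $K$-bilinear form $\Tr_{Z/K}\Trd(u^*H_0u')$ on $M$ is symmetric and non-degenerate. Its adjoint involution on $M_2(D)$ is $X^\dagger=H_0^{-1}X^*H_0$. Let $\cA$ be the $Z$-algebra generated by the self-adjoint matrices $H_0^{-1}H_i$.

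A $D$-submodule of half dimension on which $H_0$ vanishes equals its own orthogonal complement. Hence $H_i$ vanishes on it if and only if it is stable under $H_0^{-1}H_i$. Over any extension of $K$, the points of $\cW(H)$ are thus the Lagrangian subspaces which are submodules for $\cA\otimes_ZD^{\mathrm{op}}$. Over $K$ itself, every non-zero vector in an isotropic submodule is a zero of $H$. So $M$ has no non-zero isotropic submodule.

\emph{Step 2: the centralizer.}
Let $J$ be the radical of $\cA$. It is nilpotent and stable under $\dagger$. If $J\ne0$, then $JM$ has rank one over $D$, and $J^2M=0$. This makes $JM$ an isotropic submodule, which is impossible. Hence $\cA$ is semisimple, and so is $\cA\otimes_ZD^{\mathrm{op}}$.

The endomorphism ring $\cE$ of the module $M$ is the centralizer of $\cA$ in $M_2(D)$. It is semisimple and stable under $\dagger$, and its centre preserves every submodule. Moreover,
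\begin{equation}\label{eq:aniso}
X^\dagger X\ne0\qquad\text{for all non-zero } X\in\cE,
\end{equation}
since otherwise $XM$ would be an isotropic submodule. In particular, a primitive central idempotent $\varepsilon\in\cE$ satisfies $\varepsilon^\dagger=\varepsilon$. Fix one, and put $\cE_1=\varepsilon\cE$ and $M_1=\varepsilon M$. Let $Z_1$ be the centre of $\cE_1$ and $K_1\subset Z_1$ the fixed field of $\dagger$. As $Z\subset Z_1$, the involution on $\cE_1$ is of the second kind.

\emph{Step 3: local conditions.}
The scheme $\cW_0$ is geometrically connected. Otherwise some Galois element would fix none of its geometric components. By Chebotarev's theorem, $\cW_0$ would then have no point over some completion.

Let $U$ be a geometric point of $\cW_0$. Then $\varepsilon U$ is Lagrangian in $M_1\otimes_K\overline K$. Decompose it by the primitive idempotents of $Z_1\otimes_K\overline K$. The dimensions of the summands are locally constant in $U$, hence constant on $\cW_0$ and invariant under the Galois group. This group permutes the idempotents transitively. So each summand has half the dimension of the corresponding summand of $M_1\otimes_K\overline K$.

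Apply this to the local points of $\cW_0$. At every place of $Z_1$, the completion of $M_1$ has a submodule of half its dimension. Submodules correspond to right ideals of the endomorphism ring, with proportional dimensions. Hence every local index of $\cE_1$ divides $\frac12\deg\cE_1$. By (F1), the algebra $\cE_1$ is not a division algebra.

Since $M$ has length at most two, $\cE_1=M_2(D_1)$ for a division algebra $D_1$. The involution $\dagger$ is adjoint to a hermitian plane over $D_1$; see \cite[Theorems 3.1 and 4.2]{KMRT}. At every place of $K_1$ which does not split in $Z_1$, a local point of $\cW_0$ provides an isotropic right ideal of half dimension, so the plane is hyperbolic there. By (F2), it is hyperbolic globally. This contradicts \eqref{eq:aniso}.
\end{proof}

For the algorithm, compute homogeneous equations for the connected components of $\cW(H)$ and run two searches in parallel. The first looks for a zero of $H$. The second looks, for each component, for a place of $K$ and a power of its maximal ideal modulo which the equations, scaled to be integral, have no primitive solution. By compactness, such a power exists exactly when the component has no point over that completion. By Proposition~\ref{prop:hasse}, exactly one of the two searches succeeds. The assertion for regular $H$ follows from Theorem~\ref{thm:main}. \qed

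\subsection{Proof of Corollary~\ref{cor:ex}}
Take $q=p$ and the single matrix $H_1=\operatorname{diag}(1,-T-c)$. This system is regular, $N=6$ is admissible, and $V_6(H)$ is the surface \eqref{eq:Sc}. There is a zero if and only if
\begin{equation}\label{eq:norm}
\tau+c+\tau^{-1}=f(\tau)f(\tau^{-1})\qquad\text{for some } f\in\F_p(\tau).
\end{equation}
If $\tau^2+c\tau+1$ is irreducible, then the left-hand side has order one at this prime and the right-hand side has even order. So \eqref{eq:norm} has no solution.

Otherwise $c=\gamma+\gamma^{-1}$ with $\gamma\in\F_p^\times$, and $(\tau+\gamma)(\tau^{-1}+\gamma)=\gamma(T+c)$. Then \eqref{eq:norm} is solvable if and only if $\gamma$ has the form $f(\tau)f(\tau^{-1})$. Such an $f$ is a unit at $\tau=1$, and evaluating there shows that this happens exactly when $\gamma$ is a square. Theorem~\ref{thm:main} now gives the last sentence of the corollary.

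The surface $S_c$ is birational to $(C_1\times C_2)/\Gamma$, where $\Gamma=\F_p^2$ acts diagonally. Here $C_1,C_2\to\PP^1$ are the $\Gamma$-covers defined by the terms of \eqref{eq:Sc} in $x$ and in $y$, respectively. Each is totally ramified over $\infty$. Their Jacobians are isogenous to products of Jacobians of curves $z^p-z=x\,b(x)$ with $b$ additive, and these are supersingular by \cite{GV}. Hence $\rho=b_2$ holds for $C_1\times C_2$, and thus for $S_c$ by \cite{Sh74}.

Finally, choose a $\Gamma$-equivariant sequence of point blow-ups $Y\to C_1\times C_2$ such that $Y\to S_c$ is a morphism. The group $\Gamma$ fixes $(\infty,\infty)$. Since a $p$-group acting on $\PP^1$ has a fixed point, $\Gamma$ also has a fixed point on $Y$. Thus $Y\to Y/\Gamma$ has no non-trivial \'etale subcover, and
\[
\pi_1(C_1)\times\pi_1(C_2)=\pi_1(Y)\longrightarrow\pi_1(S_c)
\]
is surjective. The strict transforms of $C_1\times\{\infty\}$ and $\{\infty\}\times C_2$ map to $S_c$ through $C_i/\Gamma=\PP^1$. So both factors have trivial image. \qed

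\section{Threefolds and curves of genus one}\label{s:three}

Let $C$ be a smooth projective curve of genus one over a global function field $K'$ of characteristic $p$. We embed $C$ as a plane cubic over an extension $L$ of $K'$, and embed $L$ in a suitable $D$. The bilinear relations between conjugate plane models will then become hermitian forms in three variables.

\subsection{Two lemmas}

\begin{lemma}\label{lem:inert}
There are a place $\mathfrak p$ of $K'$ and a closed point $P\in C$ of degree greater than $9$ whose residue field $L$ is separable over $K'$, with $\mathfrak p$ inert in $L$.
\end{lemma}

\begin{proof}
Choose a place $\mathfrak p$ of good reduction, with residue field $\kappa$ and special fibre $C_0$. Choose a line bundle of large degree $d$ on $C$ and extend it to the smooth model. Let $\kappa_d/\kappa$ be the extension of degree $d$.

By Lang's theorem, the trace $C_0(\kappa_d)\to\Pic^d(C_0)$ is surjective. Its fibres have $\#C_0(\kappa_d)/\#C_0(\kappa)$ elements. For large $d$, this exceeds the number of points defined over proper subextensions. So the reduced line bundle has a section whose divisor is one closed point of degree $d$. This section lifts, since $H^1$ vanishes. The divisor of a lift is the required point $P$.
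\end{proof}

The next lemma is classical and appears, for instance, in the theory of Sklyanin algebras \cite{ATV}. We include its short proof.

\begin{lemma}\label{lem:bilinear}
Let $E$ be a smooth projective curve of genus one over an algebraically closed field. Let $\varphi_1,\varphi_2\colon E\to\PP^2$ be the embeddings given by line bundles $\cL_1,\cL_2$ of degree $3$. Let $I$ be the space of bilinear forms vanishing on $(\varphi_1,\varphi_2)(E)$.
\begin{enumerate}
\item If $\cL_1\cong\cL_2$, identify the planes so that $\varphi_1=\varphi_2$. Then $I$ is the space of alternating forms, and its common zeros form the diagonal.
\item If $\cL_1\not\cong\cL_2$, then the set of common zeros of $I$ is $(\varphi_1,\varphi_2)(E)$, and $I$ contains a non-degenerate form.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) holds because a smooth plane cubic lies on no conic.

For (ii), let $U\subset H^0(\cL_1)$ be a pencil and consider the multiplication map
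\[
m_U\colon U\otimes H^0(\cL_2)\longrightarrow H^0(\cL_1\otimes\cL_2)
\]
between spaces of dimension six. If $U$ has no base point, the kernel is $H^0(\cL_2\otimes\cL_1^{-1})=0$, so $m_U$ is bijective. Otherwise $U$ has a single base point $Q$. The kernel is then $H^0(\cL_2\otimes\cL_1^{-1}(Q))$, of dimension one, and the image consists of all sections vanishing at $Q$.

A common zero of $I$ is a pair of non-zero linear forms $\xi_i$ on $H^0(\cL_i)$ such that $\xi_1(s)\xi_2(t)=\lambda(st)$ for some linear form $\lambda$. For $U=\ker\xi_1$, the form $\lambda\ne0$ kills the image of $m_U$. Hence $U$ has a base point $Q$, and $\lambda$ is evaluation at $Q$ up to a scalar. So the zero is $(\varphi_1(Q),\varphi_2(Q))$.

Every degenerate element of $I$ lies in the kernel of some $m_U$. These elements therefore form at most a curve in $\PP(I)$, whereas $\dim I\ge3$.
\end{proof}

\subsection{The hermitian system}
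Take $\mathfrak p$, $P$ and $L$ from Lemma~\ref{lem:inert}. By Riemann--Roch, there is a function in $K'$ whose only pole is at $\mathfrak p$, of order prime to $p$. We identify it with $T$. Then $L$ is a separable extension of $K=\F_p(T)$ with a single place above $T=\infty$. Put $a=[L:K]$ and $q=p^a$.

The place $T=\infty$ splits in $Z$ into $\pi=0$ and $\pi=\infty$. Hence $LZ=L\otimes_KZ$ is a field of degree $a$ over $Z$, with local degree $a$ at these two places. Since $D$ is split elsewhere, $LZ$ splits $D$. We can therefore embed $LZ$ in $D$ as a maximal subfield.

The \'etale $Z$-algebra $L\otimes_KL\otimes_KZ$ acts on $D$ by
\[
(l\otimes l'\otimes z)\cdot b=z\,l^*\,b\,l'.
\]
The action is faithful, because this algebra embeds in $D\otimes_ZD^{\mathrm{op}}=\operatorname{End}_Z(D)$. It has the same dimension $a^2$ as $D$, so $D$ is a free module of rank one. Fix a generator $b_0$. A matrix $\beta\in M_3(L\otimes_KL)$ gives a matrix $\beta\cdot b_0\in M_3(D)$, and
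\begin{equation}\label{eq:transfer}
v^*(\beta\cdot b_0)\,v=\Bigl(\sum_{s,t}\beta_{st}\,(v_s\otimes v_t)\Bigr)\cdot b_0\qquad\text{for } v\in L^3.
\end{equation}

Regard $P$ as an $L$-rational point, and let $\varphi\colon C_L\to\PP^2_L$ be the embedding given by $|3P|$. Let $\Sigma$ be the set of $K$-embeddings of $L$ in $K^{\mathrm{sep}}$. A matrix $\beta$ as above has a component $\beta_{\sigma\sigma'}$ for each pair $\sigma,\sigma'\in\Sigma$. If $\sigma$ and $\sigma'$ agree on $K'$, let $I_{\sigma\sigma'}$ be the space of bilinear forms vanishing on $(\varphi^\sigma,\varphi^{\sigma'})(C^\sigma)$. Otherwise put $I_{\sigma\sigma'}=0$. This collection is stable under the Galois group, so it descends to an $L\otimes_KL$-submodule $I\subset M_3(L\otimes_KL)$.

Let $\cB\subset M_3(D)$ be the $Z$-span of $I\cdot b_0$. Let $H$ be a basis, with entries in $\Lambda$, of the $K$-vector space $\{B+B^*:B\in\cB\}$. Considering $B$ and $\pi B$, we see that $\cB$ lies in the $Z$-span of $H$. Thus $v\ne0$ is a zero of $H$ if and only if $v^*Bv=0$ for all $B\in\cB$.

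\begin{proposition}\label{prop:points}
The system $H$ has a zero if and only if $C(K')\ne\emptyset$.
\end{proposition}

\begin{proof}
If $Q\in C(K')$, then a coordinate vector $v\in L^3$ of $\varphi(Q)$ is a zero by \eqref{eq:transfer}.

Conversely, let $v$ be a zero. Multiplying on the right, we may assume that one coordinate equals $1$. Let $\eta\in L\otimes_KL$ be the idempotent of the diagonal, and put $b_1=\eta\cdot b_0\ne0$. Then $l^*b_1=b_1l$ for all $l\in L$. Each $I_{\sigma\sigma}$ consists of all alternating forms, so
\[
b_1\,l\,v_s=v_s^*\,b_1\,l\qquad(l\in L,\ 1\le s\le3).
\]
The case $l=1$ gives $v_s^*b_1=b_1v_s$. It follows that $v_s$ commutes with $L$, so $v_s\in LZ$. On $LZ$, the map $x\mapsto b_1^{-1}x^*b_1$ is the non-trivial automorphism over $L$, and it fixes $v_s$. Hence $v\in L^3$. By \eqref{eq:transfer}, the pair $(v^\sigma,v^{\sigma'})$ is a common zero of $I_{\sigma\sigma'}$ for all $\sigma,\sigma'$.

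The point $P$ has more than nine conjugates over $K'$. So for each $\sigma$ there is a $\sigma'$ agreeing with it on $K'$ such that $3P^\sigma\not\sim3P^{\sigma'}$. Lemma~\ref{lem:bilinear}(ii) shows that $v$ represents $\varphi(Q)$ for some $Q\in C(L)$. Both parts of that lemma then give $Q^\sigma=Q^{\sigma'}$ whenever $\sigma$ and $\sigma'$ agree on $K'$. Since $L/K'$ is separable, $Q\in C(K')$.
\end{proof}

\begin{lemma}\label{lem:invertible}
The space $\cB$ contains an invertible matrix.
\end{lemma}

\begin{proof}
As $Z$ is infinite, we may check this after extending scalars from $Z$ to $\overline K$. Then $D$ becomes $M_a(\overline K)$, and the subfields $L$ and $L^*$ each determine a decomposition of $\overline K{}^a$ into lines indexed by $\Sigma$. In these two decompositions, $\beta\cdot b_0$ is a block matrix. Its $(\sigma,\sigma')$ block is a fixed non-zero multiple of $\beta_{\sigma\sigma'}$, and the blocks range independently over the spaces $I_{\sigma\sigma'}\otimes\overline K$.

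Partition the embeddings with a given restriction to $K'$ according to the linear equivalence class of $3P^\sigma$. There are at least two parts, and they have equal size because the Galois group permutes them transitively. So there is a permutation $\sigma\mapsto\sigma'$ of $\Sigma$ which preserves the restriction to $K'$ and takes each part to a different one. By Lemma~\ref{lem:bilinear}(ii), we can put a non-degenerate form in each position $(\sigma,\sigma')$ and zero elsewhere. The resulting matrix is invertible.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:three}}
By Lemmas~\ref{lem:invertible} and~\ref{lem:regular}, we may choose the basis $H$ to be regular. Take an admissible $N$ and $k=\overline\F_p$. By the resolution theorem of Cossart and Piltant \cite{CP}, every projective threefold over a perfect field has a smooth projective birational model. Let $X_C$ be such a model of $V_N(H)$. Both assertions follow from Theorem~\ref{thm:main} and Proposition~\ref{prop:points}.

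All steps are effective. The data $\mathfrak p$, $P$, $T$, the embedding of $L$ in $D$, the generator $b_0$, the regular basis and $N$ can be found by enumeration, since they exist and their defining properties can be tested. The module $I$ is computed by linear algebra. The model $X_C$ is found by enumerating smooth projective threefolds together with pairs of mutually inverse rational maps. \qed

\subsection{Proof of Corollary~\ref{cor:three}}
Part (ii) follows directly from Theorem~\ref{thm:three}.

For (i), note that \eqref{eq:transfer} persists under base change. Hence $Q\mapsto\varphi(Q)D$ defines a $K$-morphism from the Weil restriction $\operatorname{Res}_{K'/K}C$ to $\cW(H)$. The source is connected. If $C$ represents a non-zero element of a Tate--Shafarevich group, then the source has a point over every completion of $K$. So does the component of $\cW(H)$ containing its image, although $V_N(H)$ is not uniruled.

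Such curves exist in every characteristic. Indeed, let $E$ and $E'$ be non-isogenous elliptic curves over a finite field $\kappa$. By Milne's formula \cite{Milne}, the Tate--Shafarevich group of $E$ over $\kappa(E')$ has order $(\#E(\kappa)-\#E'(\kappa))^2$. This is greater than $1$ when $E$ is ordinary and $E'$ is its quadratic twist. \qed

\begin{thebibliography}{KMRT98}

\bibitem[ATV90]{ATV}
M.~Artin, J.~Tate and M.~Van den Bergh, \emph{Some algebras associated to automorphisms of elliptic curves}, in: The Grothendieck Festschrift I, Progr.\ Math.\ 86, Birkh\"auser, 1990, 33--85.

\bibitem[BY26]{BY}
T.~Boege and G.~Yashfe, \emph{Recognition of algebraic matroids is undecidable}, preprint arXiv:2607.14907 (2026).

\bibitem[Chu25]{Church}
B.~Church, \emph{Obstructions to unirationality for product-quotient surfaces over $\overline\F_p$}, preprint (2025).

\bibitem[CP08]{CP}
V.~Cossart and O.~Piltant, \emph{Resolution of singularities of threefolds in positive characteristic I, II}, J.~Algebra \textbf{320} (2008), 1051--1082; \textbf{321} (2009), 1836--1976.

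\bibitem[GV92]{GV}
G.~van der Geer and M.~van der Vlugt, \emph{Reed--Muller codes and supersingular curves I}, Compositio Math.\ \textbf{84} (1992), 333--367.

\bibitem[Gos96]{Goss}
D.~Goss, \emph{Basic structures of function field arithmetic}, Springer, 1996.

\bibitem[Har75]{Harder}
G.~Harder, \emph{\"Uber die Galoiskohomologie halbeinfacher algebraischer Gruppen III}, J.~reine angew.\ Math.\ \textbf{274/275} (1975), 125--138.

\bibitem[KS24]{KS}
T.~Katsura and M.~Sch\"utt, \emph{Normal forms for quasi-elliptic Enriques surfaces and applications}, \'Epijournal G\'eom.\ Alg\'ebrique \textbf{8} (2024), Art.~8.

\bibitem[KMRT98]{KMRT}
M.-A.~Knus, A.~Merkurjev, M.~Rost and J.-P.~Tignol, \emph{The book of involutions}, Amer.\ Math.\ Soc., 1998.

\bibitem[Mah41]{Mahler}
K.~Mahler, \emph{An analogue to Minkowski's geometry of numbers in a field of series}, Ann.\ of Math.\ \textbf{42} (1941), 488--522.

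\bibitem[Mil68]{Milne}
J.\,S.~Milne, \emph{The Tate--\v Safarevi\v c group of a constant abelian variety}, Invent.\ Math.\ \textbf{6} (1968), 91--105.

\bibitem[Oes84]{Oesterle}
J.~Oesterl\'e, \emph{Nombres de Tamagawa et groupes unipotents en caract\'eristique $p$}, Invent.\ Math.\ \textbf{78} (1984), 13--88.

\bibitem[Poo95]{Poonen}
B.~Poonen, \emph{Local height functions and the Mordell--Weil theorem for Drinfeld modules}, Compositio Math.\ \textbf{97} (1995), 349--368.

\bibitem[Rei75]{Reiner}
I.~Reiner, \emph{Maximal orders}, Academic Press, 1975.

\bibitem[RS78]{RS}
A.\,N.~Rudakov and I.\,R.~Shafarevich, \emph{Supersingular K3 surfaces over fields of characteristic $2$}, Izv.\ Akad.\ Nauk SSSR Ser.\ Mat.\ \textbf{42} (1978), 848--869.

\bibitem[Shi74]{Sh74}
T.~Shioda, \emph{An example of unirational surfaces in characteristic $p$}, Math.\ Ann.\ \textbf{211} (1974), 233--236.

\bibitem[Shi77]{Sh77}
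T.~Shioda, \emph{Some results on unirationality of algebraic surfaces}, Math.\ Ann.\ \textbf{230} (1977), 153--168.

\bibitem[SK79]{SK}
T.~Shioda and T.~Katsura, \emph{On Fermat varieties}, T\^ohoku Math.\ J.\ \textbf{31} (1979), 97--115.

\bibitem[Zou26]{Zou}
H.~Zou, \emph{Rational multisections and unirationality of supersingular K3 surfaces}, preprint arXiv:2611.26115 (2026).

\end{thebibliography}
\end{document}
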